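\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{lm}{Lemma}[section]
\numberwithin{equation}{section}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\overline{Ric}}
\newcommand{\area}{\operatorname{area}}

\begin{document}
\title{Evolving symplectic surfaces by their mean curvature:\\ the optimal pinching of the K\"ahler angle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the mean curvature flow of symplectic surfaces in a compact K\"ahler surface whose metric is Einstein or evolves by the K\"ahler--Ricci flow. We prove that a surface of degree one in $\CP^2$ whose K\"ahler angle satisfies $\cos\alpha\geq 2\sqrt2/3$ converges to a line, with no assumption on its second fundamental form. Under the strict inequality, every smooth holomorphic curve in a K\"ahler--Einstein surface of positive scalar curvature is stable under $C^0$-small perturbations. The constant is optimal. Moreover, in any compact K\"ahler--Einstein surface, every embedded symplectic surface is symplectically isotopic to one whose flow becomes singular in finite time.
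\end{abstract}

{\footnotesize\textbf{Keywords}: symplectic mean curvature flow, K\"ahler--Ricci flow, K\"ahler angle, finite time singularity}

\section{Introduction}

Let $(M,J,\bar g)$ be a compact K\"ahler surface with K\"ahler form $\omega$, and let $F(\cdot,t):\Sigma\to M$ be immersions of a closed oriented surface satisfying
\begin{equation}\label{flow}
\left\{
\begin{aligned}
\frac{\partial F}{\partial t}&=H,\\
\frac{\partial \bar g}{\partial t}&=-\Ric+\lambda\bar g,
\end{aligned}
\right.
\end{equation}
where $H$ is the mean curvature vector of $\Sigma_t=F(\Sigma,t)$ and $\lambda$ is a constant. If $\Ric=\lambda\bar g$, the background does not move and (\ref{flow}) is the usual mean curvature flow. The K\"ahler angle $\alpha\in[0,\pi]$ is defined by $F^*\omega=\cos\alpha\,d\mu$. The surface is symplectic if $\cos\alpha>0$ and holomorphic if $\cos\alpha\equiv1$.

In a K\"ahler--Einstein background, Chen--Tian \cite{CT}, Chen--Li \cite{CL} and Wang \cite{Wa} showed that symplectic surfaces stay symplectic, and the last two papers rule out Type I singularities. If $\lambda>0$, the angle decays as long as the flow exists. This suggests deforming symplectic surfaces to holomorphic curves by the flow, as an approach to the symplectic isotopy problem \cite{Ti}.

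The general convergence theorems known to us all control the regularity of the initial surface. Han and Li \cite{HL1} require the angle to be small in terms of a regularity scale of $\Sigma_0$. In \cite{HL2} they treat the system (\ref{flow}) when the metric is close to an Einstein metric and the surface is close to a holomorphic curve. In $\CP^2$, Han, Li and Yang \cite{HLY} combine a lower bound for $\cos\alpha$ with a pinching of $|A|^2$ by $|H|^2$. In the opposite direction, Neves \cite{Ne} produced singularities of the Lagrangian flow in Calabi--Yau surfaces. Lotay and Oliveira \cite{LO} found circle invariant almost calibrated examples in hyperk\"ahler $4$-manifolds, and these are symplectic after a hyperk\"ahler rotation. To our knowledge two questions have remained open when $\lambda>0$. Can the symplectic flow become singular in finite time? Can a bound on the angle replace the assumptions on the second fundamental form?

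We answer both, and the two answers meet at the constant
\[\delta_*=\frac{2\sqrt2}{3}.\]

\begin{thm}\label{t1}
Let $\Sigma_0$ be a closed immersed surface of degree one in $\CP^2$, with the Fubini--Study metric. If $\cos\alpha\geq\delta_*$, then the mean curvature flow of $\Sigma_0$ exists for all time and converges smoothly to a complex line.
\end{thm}

\begin{thm}\label{t2}
Let $\lambda>0$, and suppose that $\bar g(t)$ exists for all $t\ge 0$ and converges exponentially in $C^\infty$ to a K\"ahler--Einstein metric. Let $\Gamma\subset M$ be a smooth connected holomorphic curve and let $\delta>\delta_*$. Then $\Gamma$ has a tubular neighbourhood $U$ with the following property. If $\Sigma_0$ is a closed surface immersed in $U$, homologous to $\Gamma$ in $U$, and $\cos\alpha\geq\delta$, then the solution of (\ref{flow}) exists for all time and converges smoothly to an embedded holomorphic curve.
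\end{thm}

The hypothesis on $\bar g(t)$ holds for every initial metric with $\lambda[\omega]=2\pi c_1(M)$ when $M$ admits a K\"ahler--Einstein metric, by the work of Perelman, Tian--Zhu \cite{TZ} and Phong--Song--Sturm--Weinkove \cite{PSSW}.

\begin{thm}\label{t3}
Let $M$ be a compact K\"ahler--Einstein surface, let $0<\delta<\delta_*$, and let $\Sigma\subset M$ be a closed embedded surface with $\cos\alpha>\delta$. Let $U$ be a neighbourhood of $\Sigma$ and let $\varepsilon>0$. Then $\Sigma$ is isotopic in $U$, through embedded symplectic surfaces, to a surface with $\cos\alpha>\delta$ whose mean curvature flow becomes singular at a time $T\leq\varepsilon$.
\end{thm}

Thus singularities occur in every symplectic isotopy class, even in that of a line in $\CP^2$. Taking $\Sigma$ holomorphic shows that $\delta_*$ cannot be lowered in Theorems \ref{t1} and \ref{t2}. We make no claim about the isotopy problem itself, or about convergence in higher degree far from a smooth curve.

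In Theorem \ref{t2} the moving background is treated as an exponentially decaying error, following Sheng and Yu \cite{SY}, who studied hypersurfaces in a Ricci flow background. As in their work, a pinching condition is shown to persist and to improve exponentially. Here the pinched quantity is the K\"ahler angle, and the difficulty is that it involves only first derivatives of $F$. To overcome this we prove a sharp density estimate: if $\cos\alpha>\delta_*$, a surface with one sheet at a large scale cannot have two sheets at a small scale. It uses the classical method of slicing by spheres and applying an isoperimetric inequality. The extremal cone lies over a $(1,2)$ torus knot. The same cones are used to construct the singularities, by a degree argument that needs no symmetry of $M$.

Section 2 contains the evolution equations and the results we quote. The density estimate is proved in Section 3 and turned into a curvature bound in Section 4. Theorems \ref{t1} and \ref{t2} are proved in Section 5, and Theorem \ref{t3} in Section 6.

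\section{Preliminaries and Evolution Equations}

Areas of immersed surfaces are counted with multiplicity. Let $e_1,e_2$ be an oriented orthonormal tangent frame. Orient the normal bundle so that $T\Sigma\oplus N\Sigma$ has the complex orientation, and let $J_\Sigma$ rotate both summands by $\pi/2$. The operator norm of $J_\Sigma-J$ is $2\sin(\alpha/2)$. For tangent vectors $X,Y$ we have $(\bar\nabla_XJ_\Sigma)Y=A(X,J_\Sigma Y)-J_\Sigma A(X,Y)$. Hence, with $D^2=\sum_k|(\bar\nabla_{e_k}J_\Sigma)e_1|^2$,
\begin{equation}\label{HJ}
H=J_\Sigma\sum_k(\bar\nabla_{e_k}J_\Sigma)e_k,\qquad |H|^2\leq2D^2 .
\end{equation}
Let $\bar R$ be the scalar curvature of $\bar g$. The next identity is due to Han and Li \cite{HL2}.

\begin{lm}\label{evo}
Under (\ref{flow}),
\[\Big(\frac{\partial}{\partial t}-\Delta\Big)\cos\alpha=D^2\cos\alpha+\frac{\bar R}{4}\sin^2\alpha\cos\alpha .\]
\end{lm}
\begin{proof}
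Write the Ricci form as $\sigma=\frac{\bar R}{4}\omega+\sigma_0$. In a fixed K\"ahler background the right side is $D^2\cos\alpha+\sigma(e_1,e_2)\sin^2\alpha$, see \cite{CL,HL2}. The motion of $\bar g$ adds
\[-\sigma(e_1,e_2)+\tfrac12\big(\Ric(e_1,e_1)+\Ric(e_2,e_2)\big)\cos\alpha .\]
Diagonalizing $\Ric$ in a unitary frame shows that $\frac12(\Ric(e_1,e_1)+\Ric(e_2,e_2))=\frac{\bar R}4+\sigma_0(e_1,e_2)\cos\alpha$. So the added term is $-\sigma_0(e_1,e_2)\sin^2\alpha$.
\end{proof}

The maximum principle gives the following.

\begin{coro}\label{decay}
If $\Sigma_0$ is symplectic, so is $\Sigma_t$, and for $s\leq t$,
\[\max_{\Sigma_t}\tan\alpha\leq\exp\Big(-\frac14\int_s^t\min_M\bar R\Big)\max_{\Sigma_s}\tan\alpha .\]
For a background as in Theorem \ref{t2}, the exponential factor is at most $Ce^{-\lambda(t-s)}$.
\end{coro}

We shall use the following standard results.

(a) A solution extends as long as $|A|$ is bounded. A bound for $|A|$ gives bounds for all $|\nabla^kA|$ at slightly later times.

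(b) Huisken's monotonicity formula \cite{Hu}. For a mean curvature flow in $\R^N$ put $\Phi_{y,s}=\frac{1}{4\pi(s-t)}\exp(-\frac{|x-y|^2}{4(s-t)})$. Then for a function $v$,
\begin{equation}\label{mono}
\frac{d}{dt}\int v\,\Phi_{y,s}=\int\Big((\partial_t-\Delta)v-\Big|H+\frac{(x-y)^\perp}{2(s-t)}\Big|^2v\Big)\Phi_{y,s}.
\end{equation}
If $y\in\Sigma_s$, the Gaussian ratio $\int_{\Sigma_t}\Phi_{y,s}$ has limit at least $1$ as $t\to s$. For a flow inside a compact submanifold of $\R^N$ with second fundamental form $II$, the quantity $e^{-Ct}\int\Phi_{y,s}$ is nonincreasing, where $C=2\sup|II|^2$.

(c) White's regularity theorem \cite{Wh}. There is $\varepsilon_0>0$ such that, if all Gaussian ratios of such a smooth flow with centre in a backward parabolic ball of radius $r$, and at scales up to $r$, are at most $1+\varepsilon_0$, then $|A|\leq C/r$ at the centre. Here $r\sup|II|\le1$.

(d) Allard's theorems \cite{Si}. Integral varifolds with locally bounded mass and first variation subconverge to an integral varifold. A stationary integral varifold is smooth near each point of density one.

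\section{A pinching estimate}

In this section $\CP^2$ has holomorphic sectional curvature $4$, so a line has area $\pi$. Fix a point $p$, and let $B_r$ be the closed ball of radius $r$ about $p$. For an immersed symplectic surface $\Sigma$ define
\[E(r)=\int_{\Sigma\cap B_r}\omega,\qquad m(r)=\frac{E(r)}{\pi\sin^2r}.\]

\begin{thm}\label{dens}
Let $0<r_1<\pi/2$, and let $\Sigma$ be properly immersed in a neighbourhood of $B_{r_1}$ with $\cos\alpha\geq\delta>\delta_*$. If $m(r_1)\leq4/3$, then $m(r)\leq4/3$ for all $r\leq r_1$. In particular,
\[\area(\Sigma\cap B_r)\leq\sqrt2\,\pi r^2\qquad\text{for }r\leq r_1 .\]
\end{thm}

Let $\vartheta$ be the connection form of the Hopf fibration $S^3\to\CP^1$, with integral $2\pi$ on the fibres. Give $\CP^1$ the metric $g_0$ of area $\pi$, so that $\frac12d\vartheta$ is its area form. In polar coordinates about $p$,
\begin{equation}\label{polar}
\bar g=dr^2+\sin^2r\cos^2r\;\vartheta^2+\sin^2r\;g_0,\qquad \omega=\tfrac12\,d(\sin^2r\;\vartheta).
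\end{equation}

\begin{lm}\label{iso}
Let $\gamma$ be a finite union of closed oriented curves in $S^3$ with $\int_\gamma\vartheta=2\pi m$ and $1\leq m\leq2$. Then the projection of $\gamma$ to $\CP^1$ has length at least $2\pi\sqrt{(m-1)(2-m)}$.
\end{lm}
\begin{proof}
Let $f$ be the $1$-periodic function equal to $\sqrt{x(1-x)}$ on $[0,1]$. It is an increasing concave function of the distance to $\mathbb Z$ and vanishes on $\mathbb Z$. So it is even and subadditive.

After a $C^1$-small perturbation of $\gamma$, the projection is immersed with finitely many transverse double points. Split it into simple loops, and let the $k$-th loop have area $\pi a_k$ on its left. Computing the holonomy gives $m\equiv\sum a_k \pmod 1$. By the isoperimetric inequality on the sphere, the $k$-th loop has length at least $2\pi f(a_k)$. The total length is therefore at least $2\pi f(m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dens}]
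For almost every $r$ the slice $\gamma_r=\Sigma\cap\partial B_r$ is a union of smooth closed curves. By (\ref{polar}) and Stokes' theorem, $\int_{\gamma_r}\vartheta=2\pi m(r)$.

Suppose $1\leq m(r)\leq2$. The vertical part of the velocity of $\gamma_r$ has total length at least $2\pi m\sin r\cos r$. By Lemma \ref{iso}, the horizontal part has total length at least $2\pi\sin r\sqrt{(m-1)(2-m)}$. Minkowski's inequality bounds the length $\ell(r)$ of $\gamma_r$:
\[\ell(r)\geq2\pi\sin r\cos r\sqrt{m^2+(m-1)(2-m)}=2\pi\sin r\cos r\sqrt{3m-2}.\]
The function $E$ is nondecreasing and right continuous. By the coarea formula, $dE\geq\delta\,\ell(r)\,dr$ as measures. Hence on any interval where $1\le m\le2$,
\begin{equation}\label{dm}
dm\geq2\cot r\,\big(\delta\sqrt{3m-2}-m\big)\,dr .
\end{equation}
At $m=4/3$ the bracket equals $\sqrt2(\delta-\delta_*)$, which is positive.

Assume that $m(r_0)>4/3$ for some $r_0<r_1$, and put $r_2=\inf\{r>r_0:m(r)\leq4/3\}$. By right continuity, $r_2>r_0$ and $m(r_2)\leq4/3$. Since $m>4/3$ on $[r_0,r_2)$ and $m$ can only jump upwards, $m(r)\to4/3$ as $r\uparrow r_2$. By (\ref{dm}), $m$ is then increasing just to the left of $r_2$. So $m\leq4/3$ there, a contradiction.

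Finally, $\area(\Sigma\cap B_r)\leq E(r)/\delta$ and $4/(3\delta_*)=\sqrt2$.
\end{proof}

\section{The curvature estimate}

We now take $\bar g(t)$ as in Theorem \ref{t2}, which includes the case of $\CP^2$. What matters about the constant $\sqrt2$ above is that it is less than $3/2$.

\begin{thm}\label{curv}
Given $c>0$, $r_1>0$ and $\Theta<3/2$, there is a constant $C$ with the following property. Suppose that a solution of (\ref{flow}) on $[0,T)$ satisfies
\begin{equation}\label{hyp}
\cos\alpha\geq c,\qquad \area\big(\Sigma_t\cap B_{\bar g(t)}(x,r)\big)\leq\Theta\pi r^2
\end{equation}
for all $x\in M$, $r\leq r_1$ and $t<T$. Then $|A|^2\leq C(1+1/t)$.
\end{thm}
\begin{proof}
Suppose not. Along a sequence of solutions, choose points at which $\min\{t,1\}|A|^2$ attains its maximum over a compact initial time interval, with maxima tending to infinity. Rescale parabolically at these points so that $|A|=1$ there. A subsequence converges to a smooth complete flow $S_t$ in $\C^2$, defined for $t\le0$, with $|A|^2\leq2$. It passes through the origin at $t=0$ with $|A|=1$, and it satisfies (\ref{hyp}) for all radii. We show that it is flat, which is a contradiction.

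\emph{Step 1. A blow-down limit.} We use the weight $v=1/\cos\alpha$, as in \cite{CL}. By Lemma \ref{evo} and (\ref{HJ}), $(\partial_t-\Delta)v\leq-\frac12|H|^2v$. The bounds on curvature and area justify (\ref{mono}) with $\Phi=\Phi_{0,0}$. Since $1\leq v\leq1/c$ and $\int\Phi\leq\Theta$, we get
\[\int_{-\infty}^{-1}\int_{S_t}\Big(\frac12|H|^2+\Big|H+\frac{x^\perp}{2|t|}\Big|^2\Big)\Phi\,d\mu\,dt<\infty .\]
So there are times $t_j\to-\infty$ such that the surfaces $S^j=|t_j|^{-1/2}S_{t_j}$ satisfy
\[\int_{S^j}\big(|H|^2+|x^\perp|^2\big)e^{-|x|^2/4}\,d\mu\to0 .\]
By (d), a subsequence converges to a stationary integral varifold $V$ with $x^\perp=0$ almost everywhere. Thus $V$ is a cone. Its area ratios are at most $\Theta$ at all points and scales. The area bound also makes the Gaussian integrals converge, so $V\neq0$ by (b).

\emph{Step 2. The limit is a plane.} A tangent cone of $V$ at a point $x\neq0$ of its support splits off a line. It is therefore a union of $k$ half-planes, counted with multiplicity, and has density $k/2\leq\Theta<3/2$. Stationarity forces $k=2$, so the density is one. By (d), $V$ is smooth away from the origin, and its link is a disjoint union of great circles. As $\Theta<2$, there is only one circle.

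It follows that $\int_{S_t}\Phi\to1$ as $t\to-\infty$. This integral is nonincreasing and has limit at least $1$ as $t\to0$, so it is constant. By (\ref{mono}) the flow is self-similar, and $|t|\sup_{S_t}|A|^2$ is constant. Since $|A|$ is bounded up to $t=0$, we get $A\equiv0$.
\end{proof}

\section{Convergence of the surface}

\begin{lm}\label{conv}
Suppose that (\ref{hyp}) holds on $[0,T)$. Let $0<\tau<T$ and $s=\max_{\Sigma_\tau}\tan\alpha$. Then for $\tau\leq t<T$,
\begin{equation}\label{Hdec}
|\nabla^kH|\leq C_k\sqrt s\,e^{-\lambda(t-\tau)/2},
\end{equation}
where $C_k$ depends only on $k$, $\tau$, the background and the constants in (\ref{hyp}). If $T$ is the maximal existence time, then $T=\infty$ and $\Sigma_t$ converges smoothly to an embedded holomorphic curve.
\end{lm}
\begin{proof}
By Theorem \ref{curv} and (a), all derivatives of $A$, and hence of $u=J_\Sigma-J$, are bounded for $t\geq\tau$. In particular the flow cannot stop at a finite time. Corollary \ref{decay} gives $|u|\leq Cs\,e^{-\lambda(t-\tau)}$. We now use the interpolation inequality
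\[\sup|\nabla^{k+1}u|^2\leq C_k\sup|u|\,\sup|\nabla^{2k+2}u| .\]
Since $\bar\nabla J=0$, (\ref{Hdec}) follows from (\ref{HJ}).

Thus $\partial_tF$ and the time derivative of the induced metric decay exponentially, together with their derivatives. So $F(\cdot,t)$ converges smoothly to an immersion with $\alpha\equiv0$. The limit has density less than $2$ at each point, so it is an embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Here $\bar R=24$. By Corollary \ref{decay}, after restarting the flow at a positive time we may assume that $\cos\alpha\geq\delta>\delta_*$ for as long as it exists. Since $\Sigma_t$ is symplectic of degree one, $E(r)\leq\pi$ for every centre. Hence $m(\pi/3)\leq4/3$. Theorem \ref{dens} gives (\ref{hyp}) with $\Theta=\sqrt2$ and $r_1=\pi/3$. By Lemma \ref{conv} the flow converges to a holomorphic curve of degree one, that is, to a line.
\end{proof}

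\begin{proof}[Proof of Theorem \ref{t2}]
Fix $\delta>\delta_1>\delta_2>\delta_*$. Let $U_\epsilon$ be the $\epsilon$-neighbourhood of $\Gamma$ for $\bar g(0)$.

\emph{Step 1.} We claim that there are $\epsilon_1,r_1>0$ and $\Theta<3/2$ with the following property. If $S\subset U_{\epsilon_1}$ is closed, is homologous to $\Gamma$ in $U_{\epsilon_1}$, and has $\cos\alpha\geq\delta_1$ for some metric $\bar g(t)$, then $S$ satisfies the area bound in (\ref{hyp}) for that metric.

Given $x$ and $t$, identify a neighbourhood of $x$ with a ball in $\CP^2$ by a holomorphic chart which is isometric at $x$. The charts can be chosen with uniform bounds. On the Fubini--Study ball $B_{2r_2}$ about $x$, the two metrics agree up to a factor that tends to $1$ as $r_2\to0$, uniformly in $x$ and $t$. So for small $r_2$, the Fubini--Study angle of $S$ satisfies $\cos\alpha\geq\delta_2$ there.

Let $0\le\chi\le1$ be a cutoff equal to $1$ on $B_{r_2}$ and supported in $B_{1.05r_2}$, and put $\beta=\chi\,\omega_{FS}$. Since $\Gamma$ is smooth and embedded, $\int_\Gamma\beta\leq1.25\,\pi r_2^2$ if $r_2$ is small. Fix such an $r_2$. The normal projection $S\to\Gamma$ has degree one, and $\area(S)\leq\delta_1^{-1}\int_\Gamma\omega$. The homotopy formula therefore gives
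\[\Big|\int_S\beta-\int_\Gamma\beta\Big|\leq C\epsilon_1\sup|d\beta|\,\area(S)\leq C'\epsilon_1 .\]
For small $\epsilon_1$ we get $E(r_2)\leq\int_S\beta\leq\frac43\pi\sin^2r_2$. Theorem \ref{dens} now bounds the Fubini--Study area ratios at $x$ by $\sqrt2$. Since $\sqrt2<3/2$, the claim follows if $r_2$ was chosen small enough.

\emph{Step 2.} Let $\Sigma_0\subset U_\epsilon$, where $\epsilon$ is much smaller than $\epsilon_1$. By Corollary \ref{decay} there is $\tau\in(0,1]$, independent of $\Sigma_0$, such that $\cos\alpha\geq\delta_1$ for $t\leq\tau$.

Let $d$ be the distance to $\Gamma$ for $\bar g(t)$. The two smallest eigenvalues of the Hessian of $d^2/2$ are $\pm\kappa d+O(d^2)$ with $\kappa$ bounded, because $\Gamma$ is minimal for each $\bar g(t)$. So along the flow, $(\partial_t-\Delta)d^2\leq Cd^2$. Hence $d\leq C\epsilon$ for $t\leq\tau$, and the surface stays in $U_{\epsilon_1}$. By Step 1 and Theorem \ref{curv}, the flow exists beyond $\tau$, and $|A|\leq C$ at time $\tau$.

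Let $w$ be a local holomorphic defining function of $\Gamma$. On $\Sigma_\tau$ we have $|w|\leq C\epsilon$ and $|\nabla^2w|\leq C$, so $|\nabla w|\leq C\sqrt\epsilon$. The tangent planes are thus $C\sqrt\epsilon$-close to the complex lines $\ker dw$. This gives $\tan\alpha\leq C\sqrt\epsilon$ on $\Sigma_\tau$.

\emph{Step 3.} If $\epsilon$ is small, Corollary \ref{decay} shows that $\cos\alpha\geq\delta_1$ for all $t\geq\tau$. As long as $\Sigma_t\subset U_{\epsilon_1}$, Step 1 and (\ref{Hdec}) apply. They show that each point moves a total distance at most $C\epsilon^{1/4}$ after time $\tau$. So for small $\epsilon$ the surface never leaves $U_{\epsilon_1/2}$. Lemma \ref{conv} completes the proof, with $U=U_\epsilon$.
\end{proof}

\section{Finite time singularities}

In this section we prove Theorem \ref{t3}. We insert into $\Sigma$ a very small family of symplectic discs which carries a nonzero degree. If all their flows were smooth, the degree would be constant in time. But after a short time the surfaces would all be nearly flat, and the degree would vanish.

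We first make $\Sigma$ holomorphic near a point $p$. Choose holomorphic coordinates $x=(z,w)$ centred at $p$ and unitary there, such that $T_p\Sigma=\{w=\kappa\bar z\}$ with $\kappa=\tan(\alpha(p)/2)<1$. Near $p$ the surface is a graph $w=f(z)$. Take a cutoff $\chi$ equal to $1$ near $0$, with small support and with $|z||d\chi|$ small. The graphs of $(1-s\chi)f$, $0\leq s\leq1$, have tangent planes close to planes $\{w=\kappa'\bar z\}$ with $0\leq\kappa'\leq\kappa$. So they satisfy $\cos\alpha>\delta$. We may therefore assume that $\Sigma$ coincides with $\{w=0\}$ near $p$.

Let $\varphi_0:\R\to[0,\pi]$ be smooth, equal to $\pi$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$, with $\varphi_0'<0$ in between. For $\zeta=re^{i\theta}\in\C$ and $|\psi|\leq\pi/2$, put $\varphi=\varphi_0(L^{-1}\log r)$ and define
\begin{gather*}
G^\psi(\zeta)=\big(ra\,e^{i\theta},\,rb\,e^{2i\theta}\big),\\
a=e^{i\sin2\varphi}(\cos\varphi+i\sin\varphi\sin\psi),\qquad b=\sin\varphi\cos\psi .
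\end{gather*}
Then $|a|^2+b^2=1$. The map equals $(\zeta,0)$ for $r\geq1$ and $(-\zeta,0)$ near $0$. For $\psi=\pm\pi/2$ it is a reparametrization of the plane $\{w=0\}$. Let $r_0$ be the radius at which $\varphi=\pi/2$. Write $\partial=\partial/\partial\zeta$ and $q=(0,1)\in S^3$.

\begin{lm}\label{model}
If $L$ is large, the following hold.

$(1)$ Each $G^\psi$ is an immersion with $\inf\cos\alpha>\delta$. It is an embedding for $\psi\neq0$. The double points of $G^0$ are the pairs $\pm\zeta$ with $|\zeta|=r_0$.

$(2)$ The map $(\zeta,\psi)\mapsto\partial G^\psi/|\partial G^\psi|$ from $\{|\zeta|\leq1\}\times[-\frac\pi2,\frac\pi2]$ to $S^3$ omits $q$ on the boundary and has degree $\pm1$ over $q$.
\end{lm}
\begin{proof}
Let a prime denote $d/d\log r$, so that $a',b'=O(1/L)$. We have
\[\partial_rG=\big((a+a')e^{i\theta},(b+b')e^{2i\theta}\big),\qquad r^{-1}\partial_\theta G=i\big(ae^{i\theta},2be^{2i\theta}\big).\]
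Without the primed terms these two vectors are orthogonal. Hence
\[\cos\alpha=\frac{1+b^2}{\sqrt{1+3b^2}}+O(1/L)\geq\delta_*-O(1/L),\]
the minimum of the first term being attained at $b^2=1/3$. Since $|G|=r$, double points have the same $r$, and they occur only where $a=0$. This happens exactly when $\psi=0$ and $r=r_0$. This proves (1).

Next,
\[2\,\partial G=\big(2a+a',(3b+b')e^{i\theta}\big).\]
Scaling the primed terms to zero is a homotopy through nonzero vectors. On the boundary the second component vanishes throughout the homotopy. The vector $(2a,3be^{i\theta})$ is a positive multiple of $q$ only at $(\varphi,\psi,\theta)=(\pi/2,0,0)$. There $\partial_\varphi a=-1$ and $\partial_\psi a=i$, so this preimage is transverse.
\end{proof}

Fix $L$. For small $\eta>0$, replace the disc $\{|z|\leq\eta\}$ of $\Sigma$ by $\zeta\mapsto\eta\,G^\psi(\zeta/\eta)$. This gives immersions $F_0^\psi:\Sigma\to U$ with $\cos\alpha>\delta$, where $\zeta=z$ is the coordinate on $\Sigma$ near $p$. For $\psi\neq0$ they are embeddings, symplectically isotopic to $\Sigma$. Let $F^\psi_t$ be their mean curvature flows.

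\begin{lm}\label{flat}
There are $\rho,\Lambda>0$, independent of $\eta$ and $\psi$, with the following property. Suppose that $F^\psi$ is smooth on $[0,t]$, where $0<t\leq\rho^2$. Let $x$ be a point of $F^\psi_t(\Sigma)$ with $|x|\leq\rho$ and $\max\{|x|,\sqrt t\}\geq\Lambda\eta$. Then $|A|\leq t^{-1/2}$ at $x$, and the tangent plane at $x$ is the graph of a real linear map $z\mapsto w$ of norm less than $1$.
\end{lm}
\begin{proof}
Otherwise there are counterexamples $(x_j,t_j,\eta_j,\psi_j)$ with $\rho_j\to0$ and $\Lambda_j\to\infty$. Embed $M$ isometrically in $\R^N$, and dilate by $t_j^{-1/2}$ about $x_j$. Consider Gaussian ratios of the dilated initial surfaces, with centre $y$ in a bounded set and $s\in[\frac14,1]$.

The inserted disc and the removed disc have area at most $C\eta_j^2$ and lie within $C\eta_j$ of $p$. So they contribute at most
\[C\,\frac{\eta_j^2}{t_j}\exp\Big(-\frac{|x_j|^2}{Ct_j}\Big)\leq\frac{C}{\Lambda_j^2}\longrightarrow0 .\]
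The dilations of the fixed smooth surface $\Sigma$ subconverge to the empty set or to a plane $P$ parallel to $\{w=0\}$. By (b), all Gaussian ratios of the dilated flows centred at $(y,s)$ are at most
\[\exp\big(-\operatorname{dist}(y,P)^2/4s\big)+o(1),\]
where the first term is $0$ in the empty case.

Points of the flow have density at least one. So the empty case does not occur, and for $s\in[\frac14,1]$ the flows converge locally into $P$. By (c) their curvature is locally bounded for $s\in[\frac12,1]$, so the convergence is smooth at $s=1$. Thus $t_j|A|^2\to0$ at $x_j$, and the tangent planes converge to $\{w=0\}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
\emph{Step 1. Some flow $F^\psi$ becomes singular.} By Corollary \ref{decay} we may decrease $\rho$ so that $\cos\alpha\geq\delta/2$ for $t\leq\rho^2$. We may also assume that, in the ball $\{|x|\leq\rho\}$, the function $|x|^2$ is convex for $\bar g$, and planes with $\cos\alpha\geq\delta/2$ are positive for the standard form $\omega_0$ of $\C^2$.

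Let $t_1=\min\{\varepsilon,c\rho^2\}$ with $c$ small, and take $\eta$ so small that $\eta<\rho/4$ and $\Lambda\eta<\min\{\rho/4,\sqrt{t_1}\}$. Suppose that every flow $F^\psi$ is smooth on $[0,t_1]$. Then $F_t^\psi$ depends continuously on $(\psi,t)$ in $C^1$.

Let $\mathcal D=\{|\zeta|\leq\rho/2\}\subset\Sigma$. By Lemma \ref{flat}, a point of $\partial\mathcal D$ moves with speed at most $Ct^{-1/2}$ while it lies in $\{\rho/4\leq|x|\leq3\rho/4\}$. For small $c$ it therefore stays in this set up to time $t_1$. The maximum principle for $|x|^2$ then gives $F_t^\psi(\mathcal D)\subset\{|x|\leq3\rho/4\}$.

On $\mathcal D$, the pullback of $\omega_0$ is $|\partial F|^2-|\bar\partial F|^2$ times the Euclidean area form, and it is positive. So $\partial F\neq0$, and
\[\mathcal G_t:\mathcal D\times[-\tfrac\pi2,\tfrac\pi2]\to S^3,\qquad \mathcal G_t(\zeta,\psi)=\frac{\partial F_t^\psi}{|\partial F_t^\psi|},\]
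is a continuous homotopy. Wherever the conclusion of Lemma \ref{flat} holds, the projection to the $z$-plane preserves orientation. At such a point $\partial z\neq0$, and hence $\mathcal G_t\neq q$.

This applies on $\partial\mathcal D$ at all times. It also applies when $\psi=\pm\pi/2$: these flows are reparametrizations of the flow of $\Sigma$, for which $\eta$ may be taken arbitrarily small in Lemma \ref{flat}. So the degree of $\mathcal G_t$ over $q$ is defined and constant. It equals $\pm1$ at $t=0$, by Lemma \ref{model}. At $t=t_1$, Lemma \ref{flat} applies at every point, so $\mathcal G_{t_1}$ omits $q$ and the degree is $0$. This is a contradiction.

Thus some flow $F^\psi$ has maximal existence time at most $\varepsilon$. If $\psi\neq0$, the theorem is proved.

\emph{Step 2. The case $\psi=0$.} We show that, if $\eta$ is small, $F_t^0$ is embedded for small $t>0$ and is isotopic to $\Sigma$.

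Write $G^0=(Z(r)e^{i\theta},W(r)e^{2i\theta})$. The function $W$ is real, and at $r=r_0$,
\[Z=0,\qquad Z_r\in\R\setminus\{0\},\qquad \operatorname{Im}Z_{rr}\neq0,\qquad W_r=1 .\]
The third relation comes from the factor $e^{i\sin2\varphi}$. Let $\zeta=r_0e^{i\theta}$ and $N=(ie^{i\theta},0)$. The tangent planes at $\zeta$ and $-\zeta$ together span the hyperplane $N^\perp$. The Euclidean mean curvature of $G^0$ and the variation of $G^\psi$ at $\psi=0$ satisfy
\[\langle H(\pm\zeta),N\rangle=\pm\frac{\operatorname{Im}Z_{rr}}{|\partial_rG^0|^2},\qquad \langle\partial_\psi G^\psi(\pm\zeta),N\rangle=\pm r_0 .\]

Now consider $K=F_t^\psi(\zeta_1)-F_t^\psi(\zeta_2)$ near the circle $\mathcal C$ of double point pairs of $F_0^0$. After dilation by $1/\eta$, the metric converges smoothly to the Euclidean one as $\eta\to0$. So for small $\eta$, the functions $c_1=\langle\partial_tK,N\rangle$ and $c_2=\langle\partial_\psi K,N\rangle$ have no zeros on $\mathcal C$. In particular $c_1c_2$ has a fixed sign. The differential of $K$ in $(\zeta_1,\zeta_2)$ has image $N^\perp$ and kernel $T\mathcal C$.

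For small $(t,\psi)$, any double point pair of $F_t^\psi$ is close to $\mathcal C$. By the last remark, its distance to $\mathcal C$ is $O(t+|\psi|)$. Expanding at the nearest point of $\mathcal C$ gives
\[0=\langle K,N\rangle=c_1t+c_2\psi+O(t^2+\psi^2).\]
This is impossible in the quadrant $\{t\geq0,\ c_1c_2\psi\geq0\}$, except at $(0,0)$. So all other nearby immersions in this quadrant are embeddings. They lie in $U$ and satisfy $\cos\alpha>\delta$.

A path in this quadrant joins $F_t^0$ to some $F_0^\psi$ with $\psi\neq0$, which is isotopic to $\Sigma$. Hence $F_t^0(\Sigma)$, for small $t>0$, is the required surface.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CL} J. Chen and J. Li, Mean curvature flow of surface in 4-manifolds, Adv. Math. 163 (2001), 287--309.
\bibitem{CT} J. Chen and G. Tian, Moving symplectic curves in K\"ahler--Einstein surfaces, Acta Math. Sin. (Engl. Ser.) 16 (2000), 541--548.
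\bibitem{HL1} X. Han and J. Li, The mean curvature flow approach to the symplectic isotopy problem, Int. Math. Res. Not. 2005, 1611--1620.
\bibitem{HL2} X. Han and J. Li, The mean curvature flow along the K\"ahler--Ricci flow, preprint, 2011.
\bibitem{HLY} X. Han, J. Li and L. Yang, Symplectic mean curvature flow in $\CP^2$, Calc. Var. Partial Differential Equations 48 (2013), 111--129.
\bibitem{Hu} G. Huisken, Asymptotic behavior for singularities of the mean curvature flow, J. Differential Geom. 31 (1990), 285--299.
\bibitem{LO} J. D. Lotay and G. Oliveira, Neck pinch singularities and Joyce conjectures in Lagrangian mean curvature flow with circle symmetry, preprint, 2023.
\bibitem{Ne} A. Neves, Finite time singularities for Lagrangian mean curvature flow, Ann. of Math. 177 (2013), 1029--1076.
\bibitem{PSSW} D. H. Phong, J. Song, J. Sturm and B. Weinkove, The K\"ahler--Ricci flow and the $\bar\partial$ operator on vector fields, J. Differential Geom. 81 (2009), 631--647.
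\bibitem{SY} W. Sheng and H. Yu, Evolving hypersurfaces by their mean curvature in the background manifold evolving by Ricci flow, arXiv preprint, 2014.
\bibitem{Si} L. Simon, Lectures on Geometric Measure Theory, Australian National University, Canberra, 1983.
\bibitem{Ti} G. Tian, Symplectic isotopy in four dimension, First International Congress of Chinese Mathematicians (Beijing, 1998), AMS/IP Stud. Adv. Math. 20, 2001.
\bibitem{TZ} G. Tian and X. Zhu, Convergence of K\"ahler--Ricci flow, J. Amer. Math. Soc. 20 (2007), 675--699.
\bibitem{Wa} M.-T. Wang, Mean curvature flow of surfaces in Einstein four-manifolds, J. Differential Geom. 57 (2001), 301--338.
\bibitem{Wh} B. White, A local regularity theorem for mean curvature flow, Ann. of Math. 161 (2005), 1487--1519.
\end{thebibliography}

\end{document}
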